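\documentclass[12pt]{article}

\usepackage{amsmath,amssymb,amsthm,a4wide}

\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\sll}{\mathfrak{sl}}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\VV}{\mathbb V}
\newcommand{\LL}{\mathbb L}
\newcommand{\PP}{\mathbb P}
\newcommand{\U}{{\rm U}}
\newcommand{\Zr}{{\rm Z}}
\newcommand{\Rc}{\mathcal R}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Kc}{\mathcal K}
\newcommand{\Pc}{\mathcal P}
\newcommand{\Yc}{\mathcal Y}
\newcommand{\Ks}{\mathsf K}
\newcommand{\Ig}{\mathfrak I}
\newcommand{\xg}{\mathfrak x}
\newcommand{\mg}{\mathfrak m}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\ot}{\otimes}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\Ga}{\Gamma}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\vk}{\varkappa}
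\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\Coind}{\operatorname{Coind}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Op}{{\rm Op}}
\newcommand{\id}{{\rm id}}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\begin{document}

\title{\Large\bf Spherical modules over the quantum affine algebras and unramified $q$-opers}
\author{Claude}
\date{Autonomous unpublished manuscript}
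\maketitle

\begin{abstract}
We determine the category of spherical modules at the critical level over the
quantum affine algebra of any simple Lie algebra, for every $q$ which is not a
root of unity. The higher Sugawara operators identify it with the category of
modules on the ind-scheme of unramified $q$-opers, which is defined by Baxter's
relations. This is a quantum counterpart of the unramified local Langlands
correspondence of Frenkel and Gaitsgory. It gives the endomorphism algebras of
all Weyl modules, the irreducible spherical modules and their characters.
The theorem also holds at infinitely many further levels, where it has no
classical analogue.
\end{abstract}

\section{Introduction}
\label{sec:int}

Let $\g$ be a simple Lie algebra over $\CC$, and suppose that $q\in\CC^\times$
is not a root of unity. A construction of Reshetikhin and
Semenov-Tian-Shansky~\cite{rs} turns a finite-dimensional representation $V$ of
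the quantum affine algebra $\U_q(\wh\g)$ into a series $\ell_V(z)$ whose
coefficients, the higher Sugawara operators, become central at the critical
level. Ding and Etingof~\cite{de} obtained from them all singular vectors of
generic Verma modules. Frenkel and Reshetikhin~\cite{fr:qa}, \cite{fr:qc}
proposed to regard them as coordinates on a space of $q$-opers, with the
$q$-characters playing the part of the Miura transformation. In type $A$,
Frappat, Jing, Molev and Ragoucy~\cite{fjmr} wrote the operators down, found
their Harish-Chandra images and derived a family of invariants of the vacuum
module; see also \cite{jlm}.

For the affine Lie algebra $\wh\g$, the description of the center by Feigin and
Frenkel~\cite{ff} is the first step of the local geometric Langlands
correspondence, whose aim is to describe the representations themselves in terms
of opers. Frenkel and Gaitsgory settled the unramified case. They identified the
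endomorphisms of a Weyl module with functions on opers without
monodromy~\cite{fg:wm} (see \cite{ffr} for another proof), and the spherical
modules with sheaves on the ind-scheme of unramified opers~\cite{fg:sph}.
The irreducible characters were found by Arakawa~\cite{a}, and the
self-extensions of the vacuum module by Frenkel and Teleman~\cite{ft}.
On the quantum side, the invariants of $h$-adic vacuum modules in type $A$ were
described in \cite{jkmy} and \cite{km}. For formal or generic $q$ one can also
transport classical characters by the Etingof--Kazhdan functor~\cite{ek}, but
this does not show how the series $\ell_V(z)$ act.

We prove the unramified correspondence for $\U_q(\wh\g)$, for all $\g$ and all
$q$ as above (Theorem~\ref{thm:main}). A $q$-oper is called unramified if
Baxter's relations have a formal solution for each exponent in a regular
integral Weyl group orbit. We show that the category of spherical modules is
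equivalent to the category of modules on the ind-scheme of such $q$-opers, with
the Sugawara operators acting as the coordinate functions. Consequently, the
irreducible spherical modules are in bijection with the unramified $q$-opers
over $\CC$, and we find their characters. We also obtain the endomorphisms and
self-extensions of every Weyl module. For the vacuum module this describes all
invariants and the relations between them.

The theorem holds whenever a certain parameter $p$, equal to $1$ at the critical
level, is a root of unity. For $p\ne1$ the Weyl modules of the corresponding
level over $\wh\g$ are irreducible, so this part of the result is purely
quantum. It resembles a phenomenon found by Dhillon and Losev~\cite{dl} in
positive characteristic. Twisted affine algebras and non-spherical integral
blocks of the category $\mathcal O$ are not treated here.

The proof uses neither the classical theorems nor a description of the whole
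center. We calculate the Poisson brackets of the Sugawara operators and obtain
pairs of conjugate variables acting on a Weyl module. They give a lower bound
for its Jantzen filtration, and the Shapovalov determinant shows that the bound
is attained. The support of the resulting block is a formal symplectic leaf,
which we identify by lifting Hamiltonian flows through the Miura transformation.
Several of these ideas have classical sources. The Poisson bracket obtained by
varying the level is due to Hayashi~\cite{h}, and the Jantzen filtration was
applied at the critical level by Ku~\cite{ku}. The division of central elements
by the shifted level, and the Poisson geometry of unramified opers, go back to
Beilinson and Drinfeld~\cite{bd}.

\section{Quantum affine algebra}
\label{sec:qaa}

Let $\Phi\supset\Phi^+$ be the roots and positive roots of $\g$, and let
$\al_i$ and $\om_i$, $i=1,\dots,n$, be the simple roots and fundamental weights.
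We write $P$ and $\Ga$ for the weight and root lattices, $\Ga_+$ for the monoid
generated by the $\al_i$, $W$ for the Weyl group, $\theta$ for the highest root
and $\rho=\sum\om_i$. Short roots have squared length $2$. Put
$q_i=q^{(\al_i,\al_i)/2}$ and $\vk=h^\vee(\theta,\theta)/2$, where $h^\vee$ is
the dual Coxeter number. We fix $\log q$; then $q^x\ne1$ for rational $x\ne0$.

The algebra $\U_q(\wh\g)$ has the Drinfeld--Jimbo generators $E_i,F_i$
$(0\leqslant i\leqslant n)$, $K_\mu$ $(\mu\in P)$ and the invertible central
element $\ga=q^c$. We set $K_i=K_{\al_i}$ for $i\ne0$ and $K_0=\ga K_{-\theta}$,
and use the coproduct
\[
\Delta(E_i)=E_i\ot K_i+1\ot E_i,\qquad
\Delta(F_i)=F_i\ot1+K_i^{-1}\ot F_i .
\]
Weights refer to $\g$, so that $E_0$ has weight $-\theta$. The degree is defined
by $\deg E_0=1$ and $\deg F_0=-1$, the other generators having degree $0$.
Let $\tau_z$ multiply elements of degree $d$ by $z^d$. The antipode satisfies
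$S^2={\rm Ad}\,K_{2\rho}\circ\tau_{q^{2\vk}}$.

We need the following facts from \cite{b}, \cite{d} and \cite{kt}, rewritten for
our coproduct. The subalgebras $\U^+$ and $\U^-$ generated by the $E_i$ and the
$F_i$ have the classical graded dimensions, and the Drinfeld pairing between
them is nondegenerate. Multiplication gives decompositions into subalgebras
\begin{equation}\label{pbw}
\U^\pm\cong A^\pm\ot H^\pm\ot B^\pm .
\end{equation}
Here $H^\pm$ is the polynomial algebra in elements $h_{i,\pm r}$, $r>0$, of
weight zero and degree $\pm r$. The weights of the augmentation ideals of $B^+$
and $A^-$ lie in $\Ga_+\setminus0$, and those of $A^+$ and $B^-$ lie in
$-\Ga_+\setminus0$. The universal $R$-matrix is $q^{c\ot d+d\ot c}\Rc$, where
$d$ is the degree operator and
\begin{equation}\label{rfac}
\Rc=q^{t}\,\Rc_A\Rc_H\Rc_B,\qquad
\Rc_H=\exp\sum_{r>0}\sum_{i,j}g_{ij}(r)\,h_{i,r}\ot h_{j,-r}.
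\end{equation}
The matrices $g(r)$ are invertible, and $q^t$ acts as $q^{(\mu,\nu)}$ on a
product of vectors of weights $\mu$ and $\nu$. The factors $\Rc_A$ and $\Rc_B$
have constant term $1$, have total weight and degree zero, and belong to
completions of $A^+\ot A^-$ and $B^+\ot B^-$. For $\ga=1$ all $h_{i,r}$ commute
and
\begin{equation}\label{tri}
\Delta(h_{i,r})=h_{i,r}\ot1+1\ot h_{i,r}
+\text{terms whose first factor has weight in $\Ga_+\setminus0$}.
\end{equation}

Finite-dimensional $\U_q(\wh\g)$-modules are taken to be of type $1$, with
$\ga=1$, and $V(z)$ is the twist of $V$ by $\tau_z$. The generalized eigenspaces
of the $h_{i,r}$ are labeled by Laurent monomials in variables $Y_{j,a}$,
$a\in\CC^\times$ \cite{fr:qc}. We normalize $h_{i,r}$ so that $Y_{j,a}$
contributes $\delta_{ij}a^r$ to its eigenvalue, and $\om_j$ to the weight.
Let $X_i$ be the $q$-character of the fundamental module with the highest
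monomial $Y_{i,1}$. By \cite{fm} and \cite{fr:qc}, it involves only the
$Y_{j,a}$ with $a\in q^\ZZ$, its other monomials have lower weights and are not
dominant, and for each $j$
\begin{equation}\label{kj}
X_i\in\Kc_j:=\CC\big[Y_{k,a}^{\pm1}\ (k\ne j),\ T_{j,a}\big],\qquad
T_{j,a}=Y_{j,a}\big(1+A_{j,aq_j}^{-1}\big).
\end{equation}
Here $A_{j,a}$ is the shift by $a$ of a monomial of weight $\al_j$. It equals
$Y_{j,aq_j}Y_{j,aq_j^{-1}}$ times a monomial in the $Y_{k,b}$ with $k\ne j$.

From now on $\U$ is the quotient of $\U_q(\wh\g)$ in which $\ga$ is a complex
number such that
\[
p=\ga^2q^{2\vk}\quad\text{is a root of unity of order $m\geqslant1$.}
\]
The critical level is $\ga=q^{-\vk}$, and then $m=1$. Complete each homogeneous
component of $\U$ with respect to the left ideals generated by the elements of
degree greater than $N$. The direct sum of the completions is an algebra
$\wt\U$, and we denote its center by $\Zr$.

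Consider a finite-dimensional representation $(V,\pi)$ together with an
invertible operator $\phi$ such that $\phi\,\pi(u)\phi^{-1}=\pi(\tau_pu)$.
Such operators were studied in \cite{cg}; for $m=1$ one takes $\phi=1$. Set
$L^+(z)=(\id\ot\pi\tau_z)\Rc_{21}$ and $L^-(z)=(\id\ot\pi\tau_z)\Rc^{-1}$, and
define
\begin{equation}\label{ell}
L(z)=L^+(z\ga^{-1})L^-(z)^{-1},\qquad G=\pi(K_{2\rho})\,\phi,\qquad
\ell_V(z)=\tr_V G\,L(z).
\end{equation}

\begin{lem}\label{lem:cent}
We have $\ell_V(z)=\sum_{r\in m\ZZ}\ell_V[r]z^{-r}$, where $\ell_V[r]\in\Zr$ has
degree $r$.
\end{lem}

\begin{proof}
We follow \cite{rs}. Put $\Delta_z=(\id\ot\pi\tau_z)\Delta$. The intertwining
property of the $R$-matrix gives $L(z)\Delta_z(u)=\Delta_{z\ga^{-2}}(u)L(z)$.
Conjugation by $G$ acts on $\pi(u)$ as $S^2\tau_{\ga^2}$. Hence
\[
GL(z)\cdot\Delta_z(u)=(\id\ot\pi\tau_zS^2)\Delta(u)\cdot GL(z).
\]
Take the trace over $V$ for $u=F_i$, and do the same for $u=E_i$ after
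multiplying on the right by $1\ot K_i^{-1}$. The result is that $\ell_V(z)$,
which has weight zero, commutes with $F_i$ and $E_i$. Conjugation by $\phi$
under the trace gives $\ell_V(pz)=\ell_V(z)$.
\end{proof}

Let $V_i$ be the irreducible module with the highest monomial
$\overline Y_{i,1}$, where $\overline Y_{j,a}=\prod_{k=1}^{m}Y_{j,ap^k}$.
It is isomorphic to $V_i(p)$, so it has a unique operator $\phi$ fixing the
highest vector. We write $\ell_i(z)=\ell_{V_i}(z)$. At the critical level these
are the Sugawara series of the fundamental representations.

\section{Main theorem}
\label{sec:mt}

Let $V^\la$ be the irreducible $\U_q(\g)$-module with the highest weight
$\la\in\h^*$. Denote by $\U^{\geqslant}$ the subalgebra of $\U$ generated by
$\U_q(\g)$ and $E_0$. The {\em Weyl module} is
$\VV_\la=\U\ot_{\U^{\geqslant}}V^\la$, where $E_0$ acts on $V^\la$ by zero.
It is graded by nonpositive integers, and $\LL_\la$ denotes its irreducible
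graded quotient. In characters, a vector of weight $\mu$ and degree $-k$
contributes $e^\mu s^k$.

A $\U$-module is {\em spherical} if it is a direct sum of modules $V^\la$ with
dominant integral $\la$ over $\U_q(\g)$, and each of its vectors is killed by
all homogeneous elements of sufficiently large degree. No grading is required.
These modules form an abelian category $\Cc$, and $\wt\U$ acts on them. Let
$\Cc_\la$ be the subcategory on which each $\ell_i[0]$ has a single generalized
eigenvalue, namely its eigenvalue on $\VV_\la$.

Let $\mathsf A$ be a commutative $\CC$-algebra. Call a family of elements
$u_r\in\mathsf A$ {\em admissible} if those with $r>0$ are nilpotent and almost
all of them are zero. In the spirit of \cite{fr:qa}, by a {\em $q$-oper} over
$\mathsf A$ we mean a tuple of series
$t_i(z)=\sum_{r\in m\ZZ}t_i[r]z^{-r}$, $i=1,\dots,n$, with admissible
coefficients. In type $A$ these are the coefficients of a scalar difference
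operator.

\begin{defin}\label{def:unr}
A {\em Baxter solution with exponent $\nu$} of a $q$-oper is a tuple
\[
Q_j(z)=z^{-2m(\nu,\om_j)/(\al_j,\al_j)}
\exp\sum_{r\in m\ZZ\setminus0}u_{j,r}z^{-r},\qquad j=1,\dots,n,
\]
with admissible coefficients $u_{j,r}$, such that each $t_i(z)$ is obtained from
$X_i$ by the substitution
\[
Y_{j,a}\mapsto Q_j(aq_j^{-1}z)\big/Q_j(aq_jz).
\]
For a dominant integral weight $\la$, the $q$-oper is {\em unramified of weight
$\la$} if it has a Baxter solution with exponent $w(\la+\rho)$ for every
$w\in W$. These $q$-opers define a functor $\Op^{\rm unr}_\la$ of $\mathsf A$.
Those without negative powers of $z$ form a subfunctor $\Op_\la$.
\end{defin}

Families of Baxter functions indexed by the Weyl group also occur in the
extended $QQ$-systems; see \cite{fh}. For $k\geqslant1$ set
\begin{equation}\label{ck}
c_k=n-\#\{\al\in\Phi^+\mid\langle\la+\rho,\al^\vee\rangle=k\}.
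\end{equation}

\begin{thm}\label{thm:main}
Let $\la$ be a dominant integral weight.
\begin{enumerate}
\item[(i)] There are linear combinations $x_a$ of the $t_i[-d_a]$ and $y_a$ of
the $t_i[d_a]$, where exactly $c_k$ of the positive integers $d_a$ equal $mk$,
which define an isomorphism
\[
\Op^{\rm unr}_\la\cong\varinjlim_N\Spec R_N,\qquad R_N=\CC[x,y]/I_N .
\]
Here $I_N$ is generated by the monomials in the $y_a$ of degree greater than
$N$, where $\deg y_a=d_a$. Moreover, $\Op_\la=\Spec R_0=\Spec\CC[x]$.

\item[(ii)] The category $\Cc$ is the direct sum of the $\Cc_\la$. The category
$\Cc_\la$ is equivalent to the category of modules on $\Op^{\rm unr}_\la$, that
is, of $\CC[x,y]$-modules in which each vector is killed by some $I_N$.
Under the equivalence, $\ell_i[r]$ acts as multiplication by the function
$t_i[r]$.

\item[(iii)] The Weyl module $\VV_\la$ corresponds to the algebra of functions
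on $\Op_\la$, which is therefore isomorphic to $\End_\U\VV_\la$. The module
$\VV_\la$ is free over this algebra, and
\[
\ch\LL_\la=\frac{\ch V^\la}
{\prod_{\al\in\Phi^+}\big(1-s^{m\langle\la+\rho,\al^\vee\rangle}\big)}\,
\prod_{k\geqslant1}\frac{(1-s^{mk})^n}
{(1-s^k)^n\prod_{\al\in\Phi}(1-e^\al s^k)} .
\]
\end{enumerate}
\end{thm}

The proof occupies Secs.~\ref{sec:hch}--\ref{sec:miura}. We first record some
consequences.

\begin{cor}\label{cor:irr}
The irreducible spherical modules are in bijection with the unramified
$q$-opers over $\CC$. The module attached to $t\in\Op_\la(\CC)$ is the quotient
of $\VV_\la$ by the relations $\ell_i(z)=t_i(z)$. Furthermore,
$\Ext^k_\Cc(\VV_\la,\VV_\mu)=0$ for $\la\ne\mu$, and
$\Ext^k_\Cc(\VV_\la,\VV_\la)$ is isomorphic to the $\CC[x]$-module of
differential $k$-forms on $\Op_\la$.
\end{cor}

\begin{proof}
The $y_a$ kill every irreducible module on $\Op^{\rm unr}_\la$. Since $\CC[x]$
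has countable dimension, its maximal ideals have residue field $\CC$.
This gives the bijection. Let $\CC[y]^\vee$ be the graded dual of $\CC[y]$.
The exact functor $M\mapsto M\ot\CC[y]^\vee$ is right adjoint to the restriction
to $\CC[x]$, so its values are acyclic for $\Hom(R_0,-)$. The Koszul
coresolution of $R_0$ by the modules $R_0\ot\CC[y]^\vee\ot\Lambda^k(y_a^*)$ now
gives $\Ext^k(R_0,R_0)=R_0\ot\Lambda^k(y_a^*)$. Send $y_a^*$ to $dx_a$.
\end{proof}

\begin{cor}\label{cor:vac}
The $\U^{\geqslant}$-invariants of the vacuum module $\VV_0$ form a polynomial
algebra generated by the coefficients of the series $\ell_i(z)\mathbf 1$.
It has free generators of degrees $-mk$ with $k>e_i$, $i=1,\dots,n$, where
$e_1,\dots,e_n$ are the exponents of $\g$.
\end{cor}

\begin{proof}
This algebra is $\End_\U\VV_0$, and the number of positive coroots of height $k$
equals the number of exponents $e_i\geqslant k$.
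\end{proof}

\begin{example}
Let $\g=\sll_2$ and $m=1$. After a shift of the argument of $Q$, the relation in
Definition~\ref{def:unr} is Baxter's equation
$t(z)Q(z)=Q(q^{-2}z)+Q(q^2z)$. A power series $t(z)$ belongs to $\Op_\la$ when
$t[0]=q^{\la+1}+q^{-\la-1}$ and the equation has a solution
$z^{-(\la+1)/2}(1+\cdots)$. There is one obstruction, at the order $\la+1$.
Thus the only relation among the Sugawara operators of negative degree is
$\ell_1[-1]=0$ on $\VV_0$, and $\ell_1[-1]^2=(q-q^{-1})^2\,\ell_1[-2]$ on
$\VV_1$.
\qed
\end{example}

\section{Harish-Chandra images and Poisson brackets}
\label{sec:hch}

Suppose we are given commuting variables $u_c$ of nonzero degrees, finitely many
in each degree. We write $\CC\{u\}$ for the span of all homogeneous formal power
series in them. In a fixed degree, only finitely many monomials have the
property that their variables of positive degree have total degree at most $N$.
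Therefore such series can be evaluated at admissible families, and homogeneous
substitutions are well defined. By the usual iteration, a homogeneous
substitution with an invertible linear part is invertible.

Let $\pi^\pm:\U^\pm\to H^\pm$ apply the counit to the outer factors of
\eqref{pbw}. For $r>0$ introduce commuting variables of degrees $r$ and $-r$ by
\[
b_{j,r}=\sum_ig_{ij}(r)h_{i,r},\qquad
b_{i,-r}=\ga^{-r}\sum_jg_{ij}(r)h_{j,-r}.
\]
The rule $\chi(u^-K_\mu u^+)=\pi^-(u^-)K_\mu\pi^+(u^+)$ defines a linear map
from $\wt\U$ to series in these variables, with coefficients in the span of the
$K_\mu$. Let $\chi_\la$ be its specialization $K_\mu\mapsto q^{(\la,\mu)}$, and
let $\ev_\la$ be the constant term of $\chi_\la$. A homogeneous central element
$z$ of nonnegative degree acts on a module with the highest weight $\la$ as the
scalar $\ev_\la(z)$. The next lemma is a version of \cite[Prop.~6.1]{fjmr}.

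\begin{lem}\label{lem:hom}
The restriction of $\chi$ to $\Zr$ is an algebra homomorphism.
\end{lem}

\begin{proof}
Let $z,z'\in\Zr$. Write $z'$ as a sum of terms $u^-K_\mu u^+$, where $u^\pm$ has
weight $\pm\nu$. Then $zz'$ is the sum of the terms $u^-zK_\mu u^+$.
If $-\nu\notin\Ga_+$, then $u^+$ lies in the left ideal of $\U^+$ generated by
the augmentation ideal of $B^+$, and $\pi^+$ kills this ideal.
If $-\nu\in\Ga_+\setminus0$, then $u^-$ lies in the right ideal of $\U^-$
generated by the augmentation ideal of $A^-$, and $\pi^-$ kills this ideal.
So only $\nu=0$ contributes. Finally, $\pi^\pm$ is multiplicative in weight
zero, since there its kernel is cut out both by the left ideal defined by
$B^\pm$ and by the right ideal defined by $A^\pm$.
\end{proof}

Applying $\chi$ to the entries of $L(z)$ and using \eqref{rfac}, we get the
matrix
\begin{equation}\label{hz}
H(z)=q^{2t}\exp\sum_j\sum_{r\ne0}b_{j,r}z^{-r}\ot\pi(h_{j,-r}).
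\end{equation}
Put $\Ks^\mu=q^{2m(\rho,\mu)}K_{2m\mu}$ and
\[
\Yc_j(z)=\Ks^{\om_j}\exp\Big(m\sum_{r\in m\ZZ\setminus0}b_{j,r}z^{-r}\Big).
\]
For $m=1$ the following formula is due to \cite{fr:qc}; cf.\
\cite[Theorem~6.2]{fjmr}.

\begin{lem}\label{lem:image}
The series $\chi(\ell_i(z))$ is obtained from $X_i$ by the substitution
$Y_{j,a}\mapsto\Yc_j(az)$.
\end{lem}

\begin{proof}
The operator $\phi$ permutes the generalized eigenspaces $V_{\mathbf m}$ of the
$h_{j,r}$. On an eigenspace preserved by $\phi$, the product of $\phi$ with a
nilpotent polynomial in the $h_{j,r}$ is nilpotent. Hence $\tr GH(z)$ is
determined by the {\em twisted character}
$\sum\tr(\phi|V_{\mathbf m})\,\mathbf m$, summed over the monomials invariant
under $a\mapsto pa$. By \eqref{hz}, we have to show that the twisted character
of $V_i$ is $X_i(\overline Y)$.

The module $V_i$ is a subquotient of a tensor product of $m$ fundamental
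modules, and the cosets $p^kq^\ZZ$ are disjoint. So its twisted character is
$X(\overline Y)$, where $X$ is a linear combination of the monomials of $X_i$ in
which $Y_{i,1}$ has coefficient $1$.

Let $\g=\sll_2$. Then $X=X_1$, because the lowest vector is obtained from the
highest one by applying $F_1^m$, and so is fixed by $\phi$. Twisted characters
are additive, and they are multiplicative by \eqref{tri}. An irreducible pair
$(V,\phi)$ has zero twisted character unless the module $V$ is irreducible, and
in that case its highest monomial is a product of the $\overline Y_{1,a}$.
Compare $V$ with the corresponding tensor product of the modules $V_1(a)$ and
use induction on the highest weight. We find that every twisted character is a
polynomial in the $T_{1,a}(\overline Y)$.

For general $\g$, restrict $V_i$ to the subalgebra generated by the $j$-th copy
of $\U_{q_j}(\wh\sll_2)$ and all $h_{k,r}$ and $K_\mu$. An irreducible module
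over this subalgebra is irreducible over $\U_{q_j}(\wh\sll_2)$, and its
monomials are obtained from the highest one by the same factors $A_{j,a}^{-1}$
as in rank one \cite[Sec.~3]{fm}. The rank one case therefore gives
$X\in\Kc_j$ for every $j$. A monomial of maximal weight in a nonzero element of
$\bigcap_j\Kc_j$ is dominant. As $X-X_i$ has no dominant monomials, it is zero.
\end{proof}

Now replace $\ga$ by $\ga e^{\hbar/2}$ to obtain a flat deformation
$\wt\U_\hbar$ of $\wt\U$ over $\CC[[\hbar]]$. We always choose lifts
$\wt z\in\wt\U_\hbar$ of homogeneous central elements to be homogeneous and of
weight zero. The formula
$\{z,z'\}=\hbar^{-1}[\wt z,\wt z\,']\bmod\hbar$ defines a Poisson bracket on
$\Zr$ \cite{h}. On series in the $b_{j,r}$ we use the bracket of
\cite{fr:qa}, \cite{fr:qc}, for which the $K_\mu$ are central and the nonzero
brackets of the variables are
\[
\{b_{j,r},b_{i,-r}\}=r\,g_{ij}(r),\qquad r>0 .
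\]

\begin{prop}\label{prop:br}
We have
$\chi\{\ell_V(z),\ell_{V'}(w)\}=\{\chi(\ell_V(z)),\chi(\ell_{V'}(w))\}$.
\end{prop}

\begin{proof}
Lift the series by formula \eqref{ell}, keeping $\phi$ fixed and writing
$\wt\ga=\ga e^{\hbar/2}$. Label $V$ by $1$ and $V'$ by $2$. Put $x=w/z$ and let
$R(x)$ be the image of $\Rc$ on $V'(w)\ot V(z)$. The Yang--Baxter equation gives
the relations \cite{rs}
\begin{align*}
R(x)L^+_2(w)L^+_1(z)&=L^+_1(z)L^+_2(w)R(x),\\
L^-_1(z)^{-1}R(x\wt\ga^{-2})L^+_2(w\wt\ga^{-1})
&=L^+_2(w\wt\ga^{-1})R(x)L^-_1(z)^{-1}.
\end{align*}
They imply
\begin{equation}\label{fus}
L_1(z)R(x\wt\ga^{-2})L_2(w)=R(x)L_{21},
\end{equation}
where
$L_{21}=L^+_2(w\wt\ga^{-1})L^+_1(z\wt\ga^{-1})L^-_1(z)^{-1}L^-_2(w)^{-1}$
is the $L$-operator of $V'(w)\ot V(z)$.

Write $\Rc=\sum a\ot b=\sum a'\ot b'$. From $(S\ot\id)\Rc=\Rc^{-1}$ we get
$\sum S^{-1}(a')a\ot bb'=1$. Hence the image $T(y)$ of
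$(S^{-2}\ot\id)\Rc^{-1}$ satisfies
\[
\tr_{12}T(y)M_1R(y)N_2=\tr M\cdot\tr N
\]
for matrices $M$ and $N$ with noncommuting entries. Take $M=GL(z)$,
$N=L(w)G$ and $y=x\wt\ga^{-2}$. The formula for $S^2$ shows that
$G_2T(y)=R(xe^{-\hbar})^{-1}G_2$, and $G_1G_2$ commutes with $R(x)$. So
\eqref{fus} gives
\[
\ell_V(z)\,\ell_{V'}(w)=\tr_{12}G_1G_2\,R(xe^{-\hbar})^{-1}R(x)\,L_{21}.
\]
These products converge in $\wt\U_\hbar$, since $L_{21}$ is a Laurent series in
$z$ and $w$ modulo each defining left ideal. The trace $\tr G_1G_2L_{21}$ does
not change when the two modules are interchanged, because $R(x)$ intertwines the
two tensor products. With $\dot R=x\,dR/dx$ we conclude that
\[
\{\ell_V(z),\ell_{V'}(w)\}=\tr_{12}G_1G_2R^{-1}\dot R\,L_{21}
-\big((V,z)\leftrightarrow(V',w)\big).
\]

The map $\chi$ replaces $L_{21}$ by the matrix $H_{21}$ given by \eqref{hz} for
$V'(w)\ot V(z)$. Consider block matrices with respect to the weight of $V'$.
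By \eqref{tri}, $H_{21}$ is triangular with the diagonal part $H_2(w)H_1(z)$,
while $RH_{21}R^{-1}$ is triangular in the opposite direction. In the
factorization $R=q^tR_AR_HR_B$ the first kind of triangularity is preserved by
$R_B$ and the second by $q^tR_AR_H$. So $R_BH_{21}R_B^{-1}$ is diagonal and
equals $H_2(w)H_1(z)$. The diagonal part of $R_BR^{-1}\dot RR_B^{-1}$ is
$R_H^{-1}\dot R_H$. Thus $\chi$ takes the first trace to
\[
\tr_{12}G_1G_2R_H^{-1}\dot R_H\,H_2(w)H_1(z)
=\sum_{r>0}\sum_{i,j}r\,g_{ij}(r)\,
\frac{\partial\chi(\ell_V(z))}{\partial b_{j,r}}\,
\frac{\partial\chi(\ell_{V'}(w))}{\partial b_{i,-r}} .
\]
Subtracting the second trace completes the proof.
\end{proof}

For $r\in m\ZZ\setminus0$ let $J_r$ be the matrix with the entries
$\partial\chi(\ell_i[r])/\partial b_{j,r}$ taken at $b=0$. Its determinant at
$q=1$ was used in \cite{de}. We need the exact value.

\begin{lem}\label{lem:jac}
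We have
$\det J_r=m^n\,\Ks^\rho\prod_{\al\in\Phi^+}\big(1-q^{-r(\al,\al)}\Ks^{-\al}\big)$.
\end{lem}

\begin{proof}
Let $f$ be the ratio of the left and right hand sides, and let $W$ act by
$\Ks^\mu\mapsto\Ks^{w\mu}$. Fix $j$. By \eqref{kj} and Lemma~\ref{lem:image},
$\chi(\ell_i(z))$ is a polynomial in shifts of the $\Yc_k(z)^{\pm1}$, $k\ne j$,
and of the image $T_j(z)$ of $T_{j,1}$. At $b=0$ these series equal
$\Ks^{\pm\om_k}$ and $\Ks^{\om_j}(1+\Ks^{-\al_j})$, which are invariant under
the simple reflection $s_j$. The chain rule gives $J_r=J'J''$, where $J'$ is
$s_j$-invariant and $J''$ is the Jacobian matrix of the coefficients of $z^{-r}$
in $T_j(z)$ and the $\Yc_k(z)$. We have
\[
\det J''=m^n\,\Ks^\rho\big(1-q_j^{-2r}\Ks^{-\al_j}\big).
\]
Since $s_j$ permutes the other positive roots, $f$ is $s_j$-invariant.

So $f$ is $W$-invariant. Its poles lie on the divisors
$\Ks^\al=q^{-r(\al,\al)}$, $\al\in\Phi^+$. Applying the longest element of $W$,
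we see that they also lie on the divisors $\Ks^\al=q^{r(\al,\al)}$. The two
families have no common component, so $f$ is a Laurent polynomial. The highest
monomials of the $X_i$ show that $f-1$ involves only $\Ks^{-\nu}$ with
$\nu\in\Ga_+\setminus0$. No such weight $-\nu$ is dominant, and therefore $f=1$.
\end{proof}

\section{Weyl modules}
\label{sec:wm}

In this section and the next, $\la$ runs over one of the following two sets.
In the {\em integral case} it is the set of dominant integral weights.
In the {\em generic case} it is a coset $\la_0+\Ga$, where the numbers
$q,q^{(\la_0,\om_1)},\dots,q^{(\la_0,\om_n)}$ are multiplicatively independent.
The generic case is an auxiliary one. There $V^\la$ is the Verma module $M^\la$
over $\U_q(\g)$, and we set $c_k=n$.

Let $\Ec$ be the semisimple category of direct sums of the modules $V^\la$ with
$\la$ in the chosen set. It is closed under those extensions which are weight
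modules. We define $\Cc$ and $\Cc_\la$ as before, with $\Ec$ in place of the
direct sums of finite-dimensional modules.

For a $\U_q(\g)$-module $E$ of finite length in the category $\mathcal O$, let
$\Ind E=\U\ot_{\U^{\geqslant}}E$. Let $\Coind E$ be the graded module coinduced
from the subalgebra generated by $\U_q(\g)$ and $F_0$. By the parabolic
triangular decomposition, $\Ind E\cong N^-\ot E$ and
$\Coind E\cong(N^+)^*\ot E$, where the graded spaces $N^\pm$ do not depend on
$\ga$ and
\[
\ch N^-=\ch(N^+)^*=\prod_{k\geqslant1}(1-s^k)^{-n}
\prod_{\al\in\Phi}(1-e^\al s^k)^{-1}.
\]
The identity map of $E$ extends to a homomorphism $S_E:\Ind E\to\Coind E$.
If $E\in\Ec$, then the homogeneous components of both modules have finite length
in $\Ec$.

Write $\VV=\VV_\la$. Let $\VV_\hbar$ be its deformation over $\CC[[\hbar]]$,
with the projection $\pr$ to the component of degree $0$. The {\em Jantzen
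filtration} consists of the images $\VV^j\subset\VV$ of the submodules
\[
\VV_\hbar^j=\{v\in\VV_\hbar\mid\pr(uv)\equiv0\bmod\hbar^j
\text{ for all }u\in\wt\U_\hbar\}.
\]
We have $\VV/\VV^1=\LL_\la$. The series $\sum_{j\geqslant1}\ch\VV^j$ is the
generating function for the orders at $\hbar=0$ of the determinants of
$S_{V^\la}$ on the spaces of fixed weight and degree \cite{j}.

By Proposition~\ref{prop:br}, for $r=mk>0$ we have
\begin{equation}\label{pair}
\big(\ev_\la\{\ell_i[r],\ell_j[-r]\}\big)_{i,j}=r\,J_r\,g(r)^{\rm t}J_{-r}^{\rm t},
\end{equation}
where $\Ks^\mu$ is specialized to $q^{2m(\la+\rho,\mu)}$. By
Lemma~\ref{lem:jac}, the matrix $J_r$ is invertible, and $\det J_{-r}$ vanishes
to the order $n-c_k$ at the point $\la$ of the line $\la+\CC\rho$. Hence the
rank $c'_k$ of \eqref{pair} satisfies $c'_k\geqslant c_k$. Choose linear
combinations $x_a$ of the $\ell_i[-d_a]$ and $y_a$ of the $\ell_i[d_a]$, with
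$c'_k$ indices $a$ for which $d_a=mk$, such that
\begin{equation}\label{xy}
\ev_\la\{y_a,x_b\}=\delta_{ab}.
\end{equation}
Number them so that $d_1\leqslant d_2\leqslant\cdots$. Let $\xg$ be the ideal of
$\CC[x]$ generated by the $x_a$, and put
$\sigma(c)=\sum_kc_k\,s^{mk}/(1-s^{mk})$.

\begin{lem}\label{lem:low}
The module $\VV$ is free over $\CC[x]$, and $\xg^j\VV\subset\VV^j$. In
particular, we have the coefficientwise inequality
$\sum_{j\geqslant1}\ch\VV^j\geqslant\sigma(c')\ch\VV$.
\end{lem}

\begin{proof}
The element $y_a$ kills $\VV$. So $\hbar^{-1}\wt y_a$ acts on $\VV_\hbar$ and
induces an operator $\partial_a$ of degree $d_a$ on $\VV$, with
$[\partial_a,x_b]=\{y_a,x_b\}$. For $b\leqslant a$ this is a central element of
nonnegative degree, so it acts as $\delta_{ab}$ by \eqref{xy}. Thus $\partial_a$
acts locally nilpotently on $\VV/(x_1,\dots,x_{a-1})\VV$, where
$[\partial_a,x_a]=1$. It follows that $x_a$ is injective on this quotient.
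The $x_a$ form a regular sequence on a graded module which is bounded above, and
so the module is free.

Let $v\in\VV^j_\hbar$ and $u\in\wt\U_\hbar$. We have
$u\wt x_a=\wt x_au+\hbar u'$ with $u'\in\wt\U_\hbar$, and $\pr(\wt x_auv)=0$
because $\deg x_a<0$. Therefore $\wt x_av\in\VV_\hbar^{j+1}$. Finally, freeness
implies $\sum_{j\geqslant1}\ch\xg^j\VV=\sigma(c')\ch\VV$.
\end{proof}

\begin{lem}\label{lem:sum}
We have $\sum_{j\geqslant1}\ch\VV^j=\sigma(c)\ch\VV$.
\end{lem}

\begin{proof}
Regard $\ga$, and hence $p$, as a variable. The Shapovalov determinant of the
Verma module $\Ind M^\mu$ at the depth $\zeta$ equals, up to a unit,
\begin{equation}\label{shap}
\prod_{\be=\al+k\delta}\ \prod_{j\geqslant1}
\big(q^{2(\mu+\rho,\al)}p^k-q^{j(\al,\al)}\big)^{\Pc(\zeta-j\be)} .
\end{equation}
Here $\be$ runs over the positive affine roots with their multiplicities, $\al=0$
for imaginary roots, and $\Pc$ is the Kostant partition function. This is the
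quantum form of the formula of Kac and Kazhdan~\cite{kk}; see \cite{dk} and
\cite[Sec.~4.1]{jo}. As the imaginary factors are essential for us, we check
them.

Up to a unit, the determinant is a polynomial in $K_0^2,\dots,K_n^2$. Its
constant term is nonzero, by the nondegeneracy of the Drinfeld pairing. Its
degree in $K_i^2$ is at most $\zeta_i\Pc(\zeta)$, where $\zeta_i$ is the $i$-th
coordinate of $\zeta$. This is exactly the degree of \eqref{shap}, so it
suffices to show that \eqref{shap} divides the determinant. For the real factors
this is the usual consequence of Verma's embeddings, which exist on a Zariski
dense subset of each hypersurface. At a root of unity of order $m$, the product
of the imaginary factors vanishes in $p$ to the order
$n\sum_{k,j\geqslant1}\Pc(\zeta-jmk\delta)$. By Lemma~\ref{lem:low} in the
generic case, the determinant vanishes there at least to this order for a
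Zariski dense set of weights $\mu$. This proves \eqref{shap}, and with it the
generic case of the lemma.

Now let $\la$ be dominant integral. The Shapovalov map of $\Ind M^\mu$ is the
composition of $S_{M^\mu}$ with the map coinduced from the Shapovalov map of
$M^\mu$. The latter contributes the factors of \eqref{shap} with $k=0$. So
$\det S_{M^\mu}$ is the product of the factors with $k>0$. This identity of
Laurent polynomials holds for all $\mu$. Up to nonzero constants, $\det S_E$ is
multiplicative in exact sequences of modules $E$. By the Weyl character formula,
the orders of $\det S_{V^\la}$ are therefore the alternating sums of the orders
of $\det S_{M^{w\cdot\la}}$, where $w\cdot\la=w(\la+\rho)-\rho$.

For $\mu=w\cdot\la$, a factor with $k>0$ vanishes at $\hbar=0$ if and only if
$m$ divides $k$ and either $\al=0$ or $j=\langle w(\la+\rho),\al^\vee\rangle$.
These zeros are simple. The imaginary factors contribute
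$n\sum_{k,j\geqslant1}s^{jmk}\ch\VV$. For a real factor, $\al'=w^{-1}\al$ is a
positive root, $j=\langle\la+\rho,\al'^\vee\rangle$ and
$w\cdot\la-j\al=ws_{\al'}\cdot\la$. After summing over $w$, the real factors
contribute
\[
-\sum_{\al'\in\Phi^+}\sum_{k\geqslant1}
s^{mk\langle\la+\rho,\al'^\vee\rangle}\ch\VV .
\]
The two contributions add up to $\sigma(c)\ch\VV$.
\end{proof}

\begin{prop}\label{prop:weyl}
We have $c'_k=c_k$ and $\VV_\la/\xg\VV_\la=\LL_\la$. In the module
$\VV_\la^\vee=\Coind V^\la$, the joint kernel of the $y_a$ is $\LL_\la$.
This module has an exhaustive increasing filtration whose quotients are shifts
of $\LL_\la$, and the shift by $-d$ occurs $\dim\CC[y]_d$ times.
\end{prop}

\begin{proof}
Since $c'_k\geqslant c_k$, Lemmas~\ref{lem:low} and \ref{lem:sum} force
$c'_k=c_k$ and $\VV^j=\xg^j\VV$. The module $\VV_\la^\vee$ is the restricted
dual of a right Weyl module, and $S_{V^\la}$ is a pairing between the right and
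left Weyl modules. The proof of Lemma~\ref{lem:low} applies to the right module,
with the roles of $x$ and $y$ interchanged. So that module is free over
$\CC[y]$, and its quotient by the $y_a$ is dual to $\LL_\la$. Dualizing the
filtration by the powers of the ideal $(y)$ gives the remaining claims.
\end{proof}

In the integral case we obtain $\ch\LL_\la=\ch\VV_\la\prod_k(1-s^{mk})^{c_k}$,
which is the formula of Theorem~\ref{thm:main}(iii).

\section{Equivalence of categories}
\label{sec:eq}

Let $\U^{\geqslant}_{>N}$ be the part of $\U^{\geqslant}$ of degree greater than
$N$, and consider the graded modules
\[
\wt\PP^N_\la=\U\ot_{\U^{\geqslant}}
\big((\U^{\geqslant}/\U^{\geqslant}_{>N})\ot_{\U_q(\g)}V^\la\big).
\]
We have $\wt\PP^0_\la=\VV_\la$. The kernel of the surjection
$\wt\PP^N_\la\to\wt\PP^{N-1}_\la$ is induced from the component of degree $N$,
so each $\wt\PP^N_\la$ has a finite filtration by shifted Weyl modules.
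For $M\in\Cc$ we have
\begin{equation}\label{lim}
\varinjlim_N\Hom_\U(\wt\PP^N_\la,M)=\Hom_{\U_q(\g)}(V^\la,M),
\end{equation}
and this is an exact functor of $M$. In particular, $M$ is a sum of quotients of
the modules $\wt\PP^N_\la$, and the $\ell_i[0]$ act on it locally finitely.
Their eigenvalues on $\VV_\la$ are the values of the characters of the
fundamental modules at the element $q^{2m(\la+\rho)}$ of the maximal torus.
These characters separate the $W$-orbits. In both of our cases they therefore
separate the weights $\la$, and $\Cc=\bigoplus\Cc_\la$.

The module $\wt\PP^N_\la$ is projective among the graded modules in $\Cc$ with
degrees at most $N$. Its endomorphisms of degree zero form a finite-dimensional
algebra, which surjects onto the same algebra for $N-1$. Lift the identity of
$\VV_\la$ to a compatible family of primitive idempotents, and let $\PP^N$ be
their images. Each $\PP^N$ is indecomposable and projective, and so has a unique
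irreducible graded quotient, namely $\LL_\la$. It belongs to $\Cc_\la$ and is
generated in degree $0$. Hence $I_N$ kills it, and it is a module over
$R_N=\CC[x,y]/I_N$.

\begin{lem}\label{lem:free}
The module $\PP^N$ is free over $R_N$, and $\PP^N/\mg\PP^N=\LL_\la$, where $\mg$
is the ideal generated by the $x_a$ and $y_a$.
\end{lem}

\begin{proof}
Put $\overline\PP=\PP^N/\mg\PP^N$ and let $E$ be its nonzero component of top
degree. Since $\overline\PP\in\Cc_\la$, the module $E$ is a direct sum of copies
of $V^\la$. Consider the natural maps $\Ind E\to\overline\PP\to\Coind E$.
By Proposition~\ref{prop:weyl}, the first one factors through a sum of copies of
$\LL_\la$, and the second one takes values in such a sum. The map between these
sums is an isomorphism, so they split off from $\overline\PP$. But
$\overline\PP$ has a unique maximal graded submodule, and hence equals $\LL_\la$.

In each fixed degree, a sufficiently high power of $\mg$ has zero image in
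$\PP^N$. So a graded linear section $\LL_\la\to\PP^N$ defines a surjection
$R_N\ot\LL_\la\to\PP^N$. It remains to compare the characters. The kernel of
$\PP^d\to\PP^{d-1}$ is induced from the component of degree $d$, which is a sum
of copies of $V^\la$. Their number is the dimension of the space of graded maps
from $\PP^d$ to the shift of $\VV^\vee_\la$ by $d$. By projectivity and
Proposition~\ref{prop:weyl}, it equals $\dim\CC[y]_d$. Thus
\[
\ch\PP^N=\sum_{d\leqslant N}\dim\CC[y]_d\,s^{-d}\ch\VV_\la=\ch R_N\cdot\ch\LL_\la .
\qedhere
\]
\end{proof}

The lemma also shows that $\PP^{N+1}/I_N\PP^{N+1}=\PP^N$. Define functors
\[
\mathsf F(M)=\varinjlim_N\Hom_\U(\PP^N,M),\qquad
\mathsf G(X)=\varinjlim_N\PP^N\ot_{R_N}X_N,
\]
where $M\in\Cc_\la$, the $\CC[x,y]$-module $X$ is the union of its submodules
$X_N$, and $X_N$ consists of the vectors killed by $I_N$. The functor
$\mathsf G$ is left adjoint to $\mathsf F$.

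\begin{prop}\label{prop:eq}
The functors $\mathsf F$ and $\mathsf G$ are mutually inverse equivalences.
\end{prop}

\begin{proof}
As a direct summand of \eqref{lim}, the functor $\mathsf F$ is exact and
commutes with direct sums. A nonzero module in $\Cc_\la$ contains a nonzero
quotient of a Weyl module, which can only be $\VV_\la=\PP^0$. So $\mathsf F$
does not kill nonzero modules. We have $\mathsf F(\LL_\la)=\CC$. By exactness
and Lemma~\ref{lem:free}, the graded $R_N$-module $\mathsf F(\PP^N)$, which is
bounded above, has one-dimensional quotient modulo $\mg$. Hence it is generated
by the identity map. It is also faithful, so $\mathsf F(\PP^N)=R_N$.
Using presentations by sums of the $R_N$, we see that
$X\to\mathsf F\mathsf G(X)$ is an isomorphism for all $X$. Then
$\mathsf G\mathsf F(M)\to M$ becomes an isomorphism after applying $\mathsf F$,
and so is an isomorphism.
\end{proof}

We have $\End_\U\PP^N=R_N$, and the action of the center on the modules $\PP^N$
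defines a graded homomorphism
\[
\varpi_\la:\Zr\to\CC\{x,y\}.
\]
Every series $f\in\CC\{x,y\}$ converges in $\Zr$, and $\varpi_\la(f)=f$.
The kernel $\Ig_\la$ of $\varpi_\la$ is the annihilator of $\Cc_\la$.
The series $\varpi_\la(\ell_i(z))$ define a $q$-oper over each $R_N$. Since the
$x_a$ and $y_a$ are linear combinations of the $\ell_i[r]$, this identifies
$\varinjlim\Spec R_N$ with the subfunctor of $q$-opers given by the equations
\begin{equation}\label{eqs}
t_i[r]=\varpi_\la(\ell_i[r])(x,y),\qquad i=1,\dots,n,\quad r\in m\ZZ .
\end{equation}
The $q$-opers without negative powers of $z$ are cut out in it by $y=0$.
To finish the proof of Theorem~\ref{thm:main}, we must show that the solutions
of \eqref{eqs} are exactly the unramified $q$-opers.

\section{Miura transformation}
\label{sec:miura}

Let $\Pi$ be the Poisson algebra $\CC\{b\}$ in the variables $b_{j,r}$ with
$r\in m\ZZ\setminus0$. The substitution
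$mb_{j,r}=(q_j^r-q_j^{-r})u_{j,r}$ and Lemma~\ref{lem:image} show that a Baxter
solution with exponent $\mu+\rho$ is the same as an admissible family of values
of the $b_{j,r}$ for which $t_i(z)=\chi_\mu(\ell_i(z))$. Thus $\chi_\mu$ is the
$q$-deformed Miura transformation.

\begin{lem}\label{lem:ideal}
In both the integral and the generic case, $\Ig_\la$ is a Poisson ideal.
\end{lem}

\begin{proof}
For homogeneous $z\in\Zr$, the map $\hbar^{-1}{\rm ad}\,\wt z$ induces a
continuous homogeneous derivation $D$ of $\wt\U$ which kills the $K_\mu$.
Given $M\in\Cc_\la$, let $u\in\wt\U$ act on
$M\ot\CC[\varepsilon]/(\varepsilon^2)$ as $u+\varepsilon D(u)$. We get a weight
module which is an extension of $M$ by $M$, and each of its vectors is killed by
the elements of large degree. So it lies in $\Cc_\la$ and is killed by
$\Ig_\la$. This means that $D(\Ig_\la)$ kills $M$.
\end{proof}

\begin{lem}\label{lem:pois}
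For every $\mu\in\h^*$, the map $\chi_\mu$ is a Poisson homomorphism
$\Zr\to\Pi$.
\end{lem}

\begin{proof}
The claim amounts to identities between Laurent polynomials in the
$q^{(\mu,\om_i)}$, so we may assume that $\mu$ is generic. We first show that
$\chi_\mu(\Ig_\mu)=0$. Let $M$ be the module with a generator $v$ of weight
$\mu$, subject to the relations that all products of more than $N$ generators
$E_i$ kill $v$. It has a finite filtration by Verma modules, so it lies in a
finite sum of the categories $\Cc_\nu$. Choose a polynomial $f$ in the
$\ell_i[0]$ with $\ev_\mu(f)=1$ which kills the summands with $\nu\ne\mu$.
If $z\in\Ig_\mu$, then $fzv=0$. By the triangular decomposition, $\chi_\mu(fz)$
contains no monomial whose factor in $H^+$ has height at most $N$. The series
$\chi_\mu(f)$ is invertible and $N$ is arbitrary, so $\chi_\mu(z)=0$ by
Lemma~\ref{lem:hom}.

Every central element is the sum of an element of $\Ig_\mu$ and a series in the
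$x_a$ and $y_a$. By Lemma~\ref{lem:ideal}, it suffices to check the claim on
such series. There it follows from Lemma~\ref{lem:image} and
Proposition~\ref{prop:br} by the Leibniz rule and continuity.
\end{proof}

Now let $\la$ be dominant integral. Extend the $x_a$ and $y_a$ to a homogeneous
basis $\{f_c\}$ of the span of the $\ell_i[r]$ with $r\ne0$. Introduce variables
$\xi_c$ of degrees $-\deg f_c$, and define
\[
\mathsf e:\Zr\to\CC\{\xi\},\qquad
\mathsf e(z)=\ev_\la\Big(\exp\Big(\sum_c\xi_c\{f_c,\,\cdot\,\}\Big)z\Big).
\]
This is a continuous graded algebra homomorphism. For $w\in W$ define
$\mathsf e_w:\Pi\to\CC\{\xi\}$ in the same way, using the Hamiltonians
$\chi_{w\cdot\la}(f_c)$ and evaluation at $b=0$. The Verma module with the
highest weight $w\cdot\la$ embeds into the one with the highest weight $\la$, so
$\ev_{w\cdot\la}=\ev_\la$ on $\Zr$. Lemmas~\ref{lem:ideal} and \ref{lem:pois}
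now give
\begin{equation}\label{flow}
\mathsf e=\mathsf e_w\circ\chi_{w\cdot\la},\qquad\mathsf e(\Ig_\la)=0 .
\end{equation}

\begin{prop}\label{prop:unr}
A $q$-oper is unramified of weight $\la$ if and only if it satisfies
\eqref{eqs}.
\end{prop}

\begin{proof}
Keep only the variables $\xi'$ attached to the $x_a$ and $y_a$, setting the
others to zero. By \eqref{flow} and \eqref{xy}, $\mathsf e$ then factors as
$\varpi_\la$ followed by a substitution $\CC\{x,y\}\to\CC\{\xi'\}$ with an
invertible linear part. Composing $\mathsf e_w$ with the inverse substitution,
we obtain a graded continuous homomorphism $\Pi\to\CC\{x,y\}$ whose composition
with $\chi_{w\cdot\la}$ is $\varpi_\la$. It takes the $b_{j,r}$ to an admissible
family in each $R_N$. So every solution of \eqref{eqs} has Baxter solutions with
all the exponents $w(\la+\rho)$.

For the converse, set $\kappa_c=f_c-\varpi_\la(f_c)(x,y)\in\Ig_\la$ for the
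basis elements other than the $x_a$ and $y_a$. By \eqref{ck}, there are
$|\Phi^+|$ such elements of positive degree and $|\Phi^+|$ of negative degree.
Denote them by $\kappa^+_c$ and $\kappa^-_c$. We claim that
\begin{equation}\label{gen}
\chi_\la(\Ig_\la)\subset\sum_c\Pi\,\chi_\la(\kappa^+_c),\qquad
\chi_{w_0\cdot\la}(\Ig_\la)\subset\sum_c\Pi\,\chi_{w_0\cdot\la}(\kappa^-_c),
\end{equation}
where $w_0$ is the longest element of $W$.

At the weight $\la$ the matrices $J_r$ with $r>0$ are invertible. Hence the
elements $\chi_\la(\kappa^+_c)$, $\chi_\la(y_a)$ and $b_{j,-r}$ with $r>0$ form
a system of coordinates for $\Pi$. The map $\mathsf e_1$ kills the
$\chi_\la(\kappa^+_c)$. The images of the other coordinates have linearly
independent linear parts. For the $\chi_\la(y_a)$ this follows from \eqref{xy},
and for the $b_{j,-r}$ from the invertibility of $J_r$ and $g(r)$. So the kernel
of $\mathsf e_1$ is generated by the $\chi_\la(\kappa^+_c)$, and by \eqref{flow}
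it contains $\chi_\la(\Ig_\la)$. At the weight $w_0\cdot\la$ the matrices $J_r$
with $r<0$ are invertible, by Lemma~\ref{lem:jac}. The same argument with
opposite degrees gives the second inclusion.

Let $t$ be an unramified $q$-oper over $\mathsf A$. Any homogeneous series $z$
in the $\ell_i[r]$ with $r\ne0$, and each $\ell_i[0]$, has a value
$z(t)\in\mathsf A$, which can be calculated from any of the Baxter solutions.
Let $\mathfrak a\subset\mathsf A$ be the ideal generated by the $\kappa^+_c(t)$.
By the first inclusion in \eqref{gen}, it contains the $\kappa^-_c(t)$ and the
differences of the two sides of \eqref{eqs}. By the second inclusion, each
$\kappa^+_c(t)$ is a combination of the $\kappa^-_{c'}(t)$ whose coefficients
are values of elements of $\Pi$ of positive degree. These values are nilpotent.
Since $\mathfrak a$ is finitely generated, Nakayama's lemma gives
$\mathfrak a=0$.
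\end{proof}

This completes the proof of Theorem~\ref{thm:main}. It also gives a description
of the endomorphism algebras by $q$-characters.

\begin{cor}\label{cor:hc}
The algebra $\End_\U\VV_\la$ is isomorphic to the subalgebra of
$\CC[b_{j,-r}\mid r>0]$ generated by the coefficients of the series obtained
from $X_1,\dots,X_n$ by the substitution
\[
Y_{j,a}\mapsto q^{2m(\la+\rho,\om_j)}
\exp\Big(m\sum_{r\in m\ZZ,\ r>0}b_{j,-r}(az)^r\Big).
\]
The isomorphism takes $\ell_i(z)$ to the image of $X_i$. In particular, the
Harish-Chandra map is injective on the invariants of the vacuum module.
\end{cor}

\begin{proof}
Compose $\chi_\la$ with the map that sends the $b_{j,r}$ with $r>0$ to zero.
The composition kills all elements of positive degree, and by \eqref{gen} it
kills $\Ig_\la$. So it factors through $\CC[x]=\End_\U\VV_\la$. By \eqref{xy}
and Proposition~\ref{prop:br}, the images of the $x_a$ have linearly independent
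linear parts, and hence are algebraically independent.
\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{a} T. Arakawa,
{\it Characters of representations of affine Kac--Moody Lie algebras at the
critical level}, arXiv:0706.1817.

\bibitem{b} J. Beck,
{\it Convex bases of PBW type for quantum affine algebras},
Comm. Math. Phys. {\bf 165} (1994), 193--199.

\bibitem{bd} A. Beilinson and V. Drinfeld,
{\it Quantization of Hitchin's integrable system and Hecke eigensheaves},
preprint.

\bibitem{cg} V. Chari and J. Greenstein,
{\it Quantum loop modules}, Represent. Theory {\bf 7} (2003), 56--80.

\bibitem{d} I. Damiani,
{\it La $R$-matrice pour les alg\`ebres quantiques de type affine non tordu},
Ann. Sci. \'Ecole Norm. Sup. {\bf 31} (1998), 493--523.

\bibitem{dk} C. De Concini and V. G. Kac,
{\it Representations of quantum groups at roots of $1$},
Progr. Math. {\bf 92}, Birkh\"auser, 1990, pp. 471--506.

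\bibitem{dl} G. Dhillon and I. Losev,
{\it Affine Harish-Chandra center in positive characteristic},
arXiv:2609.23560.

\bibitem{de} J. Ding and P. Etingof,
{\it The center of a quantum affine algebra at the critical level},
Math. Res. Lett. {\bf 1} (1994), 469--480.

\bibitem{ek} P. Etingof and D. Kazhdan,
{\it Quantization of Lie bialgebras, VI},
Transform. Groups {\bf 13} (2008), 527--539.

\bibitem{ff} B. Feigin and E. Frenkel,
{\it Affine Kac--Moody algebras at the critical level and Gelfand--Dikii
algebras}, Int. J. Mod. Phys. A {\bf 7}, Suppl. 1A (1992), 197--215.

\bibitem{ffr} B. Feigin, E. Frenkel and L. Rybnikov,
{\it On the endomorphisms of Weyl modules over affine Kac--Moody algebras at the
critical level}, arXiv:0802.3872.

\bibitem{fjmr} L. Frappat, N. Jing, A. Molev and E. Ragoucy,
{\it Higher Sugawara operators for the quantum affine algebras of type $A$},
Comm. Math. Phys. {\bf 345} (2016), 631--657.

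\bibitem{fg:wm} E. Frenkel and D. Gaitsgory,
{\it Weyl modules and opers without monodromy}, arXiv:0706.3725.

\bibitem{fg:sph} E. Frenkel and D. Gaitsgory,
{\it Local geometric Langlands correspondence: the spherical case},
Adv. Stud. Pure Math. {\bf 54} (2009), 167--186.

\bibitem{fh} E. Frenkel and D. Hernandez,
{\it Extended Baxter relations and $QQ$-systems for quantum affine algebras},
Comm. Math. Phys. {\bf 405} (2024).

\bibitem{fm} E. Frenkel and E. Mukhin,
{\it Combinatorics of $q$-characters of finite-dimensional representations of
quantum affine algebras}, Comm. Math. Phys. {\bf 216} (2001), 23--57.

\bibitem{fr:qa} E. Frenkel and N. Reshetikhin,
{\it Quantum affine algebras and deformations of the Virasoro and
$\mathcal W$-algebras}, Comm. Math. Phys. {\bf 178} (1996), 237--264.

\bibitem{fr:qc} E. Frenkel and N. Reshetikhin,
{\it The $q$-characters of representations of quantum affine algebras and
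deformations of $\mathcal W$-algebras},
Contemp. Math. {\bf 248} (1999), 163--205.

\bibitem{ft} E. Frenkel and C. Teleman,
{\it Self-extensions of Verma modules and differential forms on opers},
Compos. Math. {\bf 142} (2006), 477--500.

\bibitem{h} T. Hayashi,
{\it Sugawara operators and Kac--Kazhdan conjecture},
Invent. Math. {\bf 94} (1988), 13--52.

\bibitem{j} J. C. Jantzen,
{\it Kontravariante Formen auf induzierten Darstellungen halbeinfacher
Lie-Algebren}, Math. Ann. {\bf 226} (1977), 53--65.

\bibitem{jkmy} N. Jing, S. Ko\v zi\'c, A. Molev and F. Yang,
{\it Center of the quantum affine vertex algebra in type $A$},
J. Algebra {\bf 496} (2018), 138--186.

\bibitem{jlm} N. Jing, M. Liu and A. Molev,
{\it Quantum Sugawara operators in type $A$}, arXiv:2212.11435.

\bibitem{jo} A. Joseph,
{\it Quantum groups and their primitive ideals}, Springer, Berlin, 1995.

\bibitem{kk} V. G. Kac and D. A. Kazhdan,
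{\it Structure of representations with highest weight of infinite-dimensional
Lie algebras}, Adv. Math. {\bf 34} (1979), 97--108.

\bibitem{kt} S. M. Khoroshkin and V. N. Tolstoy,
{\it The universal $R$-matrix for quantum untwisted affine Lie algebras},
Funct. Anal. Appl. {\bf 26} (1992), 69--71.

\bibitem{km} S. Ko\v zi\'c and A. Molev,
{\it Center of the quantum affine vertex algebra associated with trigonometric
$R$-matrix}, J. Phys. A {\bf 50} (2017), 325201.

\bibitem{ku} J.-M. Ku,
{\it Structure of the Verma module $M(-\rho)$ over Euclidean Lie algebras},
J. Algebra {\bf 124} (1989), 367--387.

\bibitem{rs} N. Yu. Reshetikhin and M. A. Semenov-Tian-Shansky,
{\it Central extensions of quantum current groups},
Lett. Math. Phys. {\bf 19} (1990), 133--142.

\end{thebibliography}

\end{document}
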